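\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Moments of quadratic $L$-functions of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the mean square of $L(1/2,\chi_p)$ over primes $p\le X$, $p\equiv 1\bmod 8$, to within $O((\log\log X)^5)$. This confirms unconditionally every term of the conjectured cubic polynomial in $\log X$ except the constant one. We also show that the $k$-th absolute moment of this family has the order of magnitude predicted by random matrix theory for every real $2\le k\le 4$.
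\end{abstract}

\maketitle

\section{Introduction}

The moments of $L(1/2,\chi_d)$ over fundamental discriminants are a basic test case for the conjectures of Keating--Snaith \cite{KS} and Conrey--Farmer--Keating--Rubinstein--Snaith \cite{CFKRS}. The first two were computed by Jutila \cite{Ju}, the third by Soundararajan \cite{So}, and the fourth by Shen and Stucky \cite{SS}, building on a method of Li \cite{Li}.

Jutila also introduced the subfamily of prime discriminants, and evaluated its first moment. Here Poisson summation over the family is unavailable, and much less is known. The leading term of the second moment was obtained under the generalized Riemann hypothesis (GRH) by Baluyot and Pratt \cite{BP}, and unconditionally in the recent preprint \cite{P1}. As far as we know, no lower order term has been established, even on GRH, and the order of magnitude of the higher moments has been known only conditionally.

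In this paper we address both questions. Write $\chi_m=\leg{m}{\cdot}$. Precise statements are given in Section \ref{sec:main}; they amount to the following.

\begin{theorem}
For the family $L(1/2,\chi_p)$, $p\equiv 1\bmod 8$, the conjectured formula for the second moment holds for the coefficients of $(\log X)^3$, $(\log X)^2$ and $\log X$. All absolute moments from the second to the fourth have the conjectured order of magnitude.
\end{theorem}

The only information on zeros of $L$-functions that we use is classical, namely the prime number theorem and the Siegel--Walfisz theorem.

\section{Earlier work and the main theorems}\label{sec:main}

Throughout, $p$ denotes a prime congruent to $1$ modulo $8$, and $\ell$ denotes an arbitrary prime. A star on a zeta or $L$-function removes the Euler factor at $2$.

\subsection{The second moment}
Put
\[
\gamma(z)=\pi^{-z/2}\,\frac{\Gamma(\frac14+\frac z2)}{\Gamma(\frac14)}\,\frac{1-2^{z-1/2}}{(1-2^{-1/2})^2},
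\]
\[
M_y(z_1,z_2)=e^{y(z_1+z_2)/2}\gamma(z_1)\gamma(z_2)\,
\frac{\zeta^*(1+2z_1)\zeta^*(1+2z_2)\zeta^*(1+z_1+z_2)}{\zeta^*(2+2z_1+2z_2)},
\]
and
\begin{equation}\label{defP}
P(y)=4\Res_{z_2=0}\,\Res_{z_1=0}\frac{M_y(z_1,z_2)}{z_1z_2}.
\end{equation}
Equivalently, $P(y)$ is the value at the origin of the holomorphic function $\sum M_y(\pm z_1,\pm z_2)$. Thus $P(\log p)$ is the mean value of $L(1/2,\chi_p)^2$ predicted by the recipe of \cite{CFKRS}; see \cite{AJS} for the recipe for prime conductors over function fields. The polynomial $P$ is cubic, with leading coefficient $\mathfrak c=(144\zeta(2)(1-2^{-1/2})^2)^{-1}$.

\begin{theorem}\label{thm:second}
For large $X$ we have
\[
\sum_{p\le X}(\log p)\,L(\tfrac12,\chi_p)^2=\frac14\int_1^X P(\log x)\,dx+O\big(X(\log\log X)^5\big).
\]
\end{theorem}

Baluyot and Pratt \cite[Theorems 1.2, 1.3]{BP} determined the order of magnitude of this sum. On GRH they obtained the main term $\frac{\mathfrak c}{4}X(\log X)^3$ with an error $O(X(\log X)^{11/4})$. They also report unpublished work of Andrade, Heath-Brown, Li, Radziwi\l\l{} and Soundararajan giving an unconditional asymptotic formula. The unconditional formula of \cite{P1} has relative error $O(1/\log_4X)$, where $\log_4$ is the fourfold iterated logarithm. Over function fields, where the Riemann hypothesis is available, the leading term is due to Andrade and Keating \cite{AK} and the next one to Bui and Florea \cite{BF}.

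\subsection{Higher moments}

\begin{theorem}\label{thm:higher}
For every real $2\le k\le4$ and large $X$ we have
\[
\sum_{p\le X}(\log p)\,|L(\tfrac12,\chi_p)|^k\asymp_k X(\log X)^{k(k+1)/2}.
\]
\end{theorem}

For $k=3$ this was shown in \cite[Theorem 1.4]{BP} under the hypothesis that $L(1/2,\chi_n)\ge0$ for all positive squarefree $n\equiv1\bmod8$. On GRH, Gao and Zhao \cite{GZ} obtained the order of magnitude of all moments in the closely related family $\chi_{8p}$.

\begin{remark}
Theorem \ref{thm:second} falls short of the full conjecture: it does not detect the constant term of $P$. Theorem \ref{thm:higher} concerns absolute values, so for the signed third moment it gives only the upper bound. Our implied constants are ineffective.
\end{remark}

\subsection{Strategy and outline}
There are three steps.

\medskip
-- \emph{Step 1: Sections \ref{sec:LS}--\ref{sec:primes}.} We average Dirichlet polynomials over $p\asymp X$ up to length $X(\log X)^{-B}$. As in \cite{BP} we use Vaughan's identity, but we cannot afford the factor $X^\varepsilon$ in Heath-Brown's large sieve \cite{HB}. The removal of this factor on dyadic intervals is the subject of the recent preprint \cite{P2}. A logarithmic loss suffices for us, and we give a short direct proof of this.

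\medskip
-- \emph{Step 2: Section \ref{sec:sieved}.} Longer polynomials are bounded by an upper bound sieve, as in \cite{BP}, followed by Soundararajan's Poisson summation \cite{So}. It is important how the approximate functional equation is cut. Its last $U$ dyadic blocks ordinarily have mean square about $U^2\log X$, because of the integers with a large square factor, and this would swamp the linear term of $P$. We use a signed cutoff with vanishing moments, which removes the factor $\log X$ altogether.

\medskip
-- \emph{Step 3: Sections \ref{sec:second}--\ref{sec:higher}.} For Theorem \ref{thm:second} we split $L(1/2,\chi_p)=S+T$ in the manner of Soundararajan and Young \cite{SY}. Step 1 evaluates $S^2+2ST$, and Step 2 bounds $T^2$. For Theorem \ref{thm:higher}, the approximate functional equation for $L(1/2,\chi_p)^2$ has length $X$, which leaves no room for a sieve or a mollifier. We cut it into pieces of length $Xe^{-u}$, with $u$ dyadic, and sieve and mollify each piece only by the primes up to $e^{cu}$. The resulting bounds form a geometric series. The mollifiers are the truncated exponentials of \cite{Ha,RS,HRS}, and the sieve is the Brun--Hooley sieve \cite{FH}.

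\section{Reduction to mean value estimates}\label{sec:reduction}

In this section we state the three estimates from which the main theorems will be deduced. Let $X$ be large, $\cL=\log X$ and $\eta=1/\cL$. We write $\tau$ for the divisor function, and $C$ for a constant that may change from line to line. Put
\[
\Av f=\frac1X\sum_{X<p\le2X}f(p)\log p,\qquad \|f\|_\theta=(\Av|f|^\theta)^{1/\theta}.
\]
By dyadic summation and the prime number theorem, Theorems \ref{thm:second} and \ref{thm:higher} follow from
\begin{align}
\Av\, L(\tfrac12,\chi_p)^2&=\Av\,P(\log p)+O((\log\cL)^5),\label{goal1}\\
\|L(\tfrac12,\chi_p)\|_k&\asymp\cL^{(k+1)/2}\qquad(2<k\le4).\label{goal2}
\end{align}

\subsection{Short polynomials}

\begin{theorem}\label{thm:LS}
Let $N\ge2$. The matrix of Jacobi symbols $\leg mn$, indexed by squarefree $m\le N$ and odd squarefree $n\le N$, has operator norm $O(\sqrt{N\log N})$.
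\end{theorem}

Let $\X$ be the random completely multiplicative function with $\X(2)=1$ and with independent uniform signs at the odd primes. We denote expectation by $\E$.

\begin{theorem}\label{thm:primes}
Given $A,K\ge1$ there is $B>0$ with the following property. If the functions $c_n\in C^1[X,2X]$ satisfy $|c_n(x)|+X|c_n'(x)|\ll\tau(n)^K(1+n\cL^B/X)^{-2}$, then
\[
\Av\sum_{n\ge1}\frac{c_n(p)}{\sqrt n}\big(\chi_p(n)-\E\X(n)\big)\ll\cL^{-A}.
\]
\end{theorem}

\subsection{Pieces of the central value}
For an integer $m\ge1$ and $r\in\{1,2\}$ put
\[
\Lambda_m(z)=m^{z/2}\gamma(z)\sum_{n\text{ odd}}\frac{\chi_m(n)}{n^{1/2+z}},\qquad
A_r(m;h)=\frac1{2\pi i}\int_{(2)}\Lambda_m(z)^rh(z)\,dz.
\]
Here $h$ will always be holomorphic in $\Re z>0$, bounded in $\Re z\ge2\eta$, and real on the real axis, so that $A_r(m;h)$ is real. The function $\gamma$ is holomorphic in $\Re z>-1/2$, decays exponentially in vertical strips, and vanishes at $z=1/2$. Since $\chi_p(2)=1$, the functional equation shows that $\Lambda_p$ is entire and even, with $\Lambda_p(0)=L(1/2,\chi_p)$. Hence
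\begin{equation}\label{AFE}
L(\tfrac12,\chi_p)^r=A_r(p;2/z).
\end{equation}

Fix a real smooth function $\rho$ supported in $[1,2]$ with $\int\rho=1$ and $\int\rho(t)t^j\,dt=0$ for $j=1,2,3$. Its Laplace transform $\kappa(z)=\int\rho(t)e^{-tz}dt$ satisfies
\begin{equation}\label{kappa}
\kappa(z)=1+O(|z|^4),\qquad \kappa(z)\ll e^{-\Re z}(1+|z|)^{-20}\qquad(\Re z\ge0).
\end{equation}
For $1\le U\le\cL$ we define the \emph{tails}
\[
T_r(m)=A_r(m;h_*),\qquad h_*(z)=\frac{2(1-\kappa(Uz))}z.
\]
By \eqref{kappa},
\begin{equation}\label{hstar}
h_*(z)\ll\min(U^4|z|^3,|z|^{-1})\qquad(\Re z\ge0).
\end{equation}

\subsection{Mollifiers and long polynomials}
Let $3\le R\le X^{1/100}$. For $j\ge1$ let $P_j$ be the set of odd primes in $(R^{e^{-j}},R^{e^{1-j}}]$, so that $\sum_{\ell\in P_j}1/\ell\ll1$. With $E_n(x)=\sum_{i\le n}x^i/i!$ and $b\in\mathbb R$, put
\[
\cQ_j(m)=\sum_{\ell\in P_j}\frac{\chi_m(\ell)}{\sqrt\ell},\qquad
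F_b(m)=\prod_{j\ge1}E_{2j}(b\cQ_j(m)).
\]
Since $\sum_j2je^{1-j}<5.1$, this is a Dirichlet polynomial of length at most $R^{5.1}$. By a lemma of Blomer, Brumley and Radziwi\l\l{} \cite[Lemma 5.1]{BBR}, one has $E_n(x)E_n(-x)\ge1$ for all real $x$ when $n$ is even. Therefore
\begin{equation}\label{FF}
F_b>0,\qquad F_bF_{-b}\ge1.
\end{equation}

\begin{theorem}\label{thm:sieved}
\leavevmode
\begin{enumerate}
\item We have $\Av\,T_1^2\ll U^3(\log\cL)^2$.
\item There is an absolute constant $B_0$ such that the following holds. Fix $0<c\le1/100$ and $0\le a\le2$. Let $B_0\log\cL\le u\le\cL$ and $R=e^{cu}$. Suppose that
\begin{equation}\label{hcond}
\begin{aligned}
h(z)&\ll u\min\big((u|z|)^3,(u|z|)^{-20}\big)&&(\Re z=2\eta),\\
h(z)&\ll e^{-u/2}&&(\Re z=\tfrac12+2\eta).
\end{aligned}
\end{equation}
Then
\[
\Av\big[A_2(p;h)^2F_{-a}(p)\big]\ll\cL^6u^{4-4a+a^2/2}.
\]
\end{enumerate}
\end{theorem}

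\section{The large sieve with a logarithmic loss}\label{sec:LS}

In this section we prove Theorem \ref{thm:LS}. The idea is that $(2w-1)$ times a completed quadratic $L$-function is odd about $w=1/2$, and so integrates to zero on the critical line. With suitable weights, every term of the resulting identity is a positive semidefinite form.

\subsection{A positive semidefinite Dirichlet series}
It suffices to prove that
\begin{equation}\label{block}
\sum_{m\le N}\mu^2(m)\Big|\sum_na_n\leg mn\Big|^2\ll N\log(2N)\sum_n|a_n|^2
\end{equation}
when $a_n$ is supported on odd squarefree $n\in(N/2,N]$ in one class modulo $4$. Indeed, the block $N/2<m\le N$, $n\le N/2$ reduces to the transpose of \eqref{block} by quadratic reciprocity, after removing a possible factor $2$ from $m$. The theorem then follows by summing over $N,N/2,N/4,\dots$.

For $n_1,n_2$ in the support let $g=(n_1,n_2)$ and $\psi=\big(\frac{\cdot}{n_1n_2/g^2}\big)$, an even primitive character. Following Zagier \cite{Za}, put
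\[
Z(w)=L(w,\psi)\prod_{\ell\mid g}\big(1-\psi(\ell)\ell^{-w}+\ell^{1-2w}\big).
\]
Then $(n_1n_2/\pi)^{w/2}\Gamma(w/2)Z(w)$ is invariant under $w\mapsto1-w$. The function $Z$ is entire unless $n_1=n_2$, when it has a simple pole at $w=1$ with residue $1$. Let $\zeta_N(s)=\prod_{\ell\le N}(1-\ell^{-s})^{-1}$.

\begin{lemma}\label{lem:psd}
For $\Re w>1$ we have
\[
\frac{Z(w)\zeta_N(1+2w)}{\zeta(2w)}=\sum_{m\ge1}\frac{K_m(n_1,n_2)}{m^w},
\]
where each kernel $K_m$ is positive semidefinite, and $K_m(n_1,n_2)=\big(\frac m{n_1}\big)\big(\frac m{n_2}\big)$ for squarefree $m$.
\end{lemma}

\begin{proof}
By the Schur product theorem we may argue one prime at a time. Let $x=\ell^{-w}$, $\iota_i=\mathbf 1_{\ell\mid n_i}$ and $\epsilon_i=\big(\frac\ell{n_i}\big)$. Let $\epsilon_i'=\big(\frac\ell{n_i/\ell}\big)$ if $\ell\mid n_i$, and $\epsilon_i'=0$ otherwise. Checking the cases $\iota_1+\iota_2=0,1,2$, we find that the Euler factor of $Z(w)/\zeta(2w)$ is
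\[
1+\epsilon_1\epsilon_2x+Dx^2+\ell\epsilon_1'\epsilon_2'x^3,\qquad D=(\ell+1)\iota_1\iota_2-\iota_1-\iota_2.
\]
If $\ell>N$, only the first two terms are present. If $\ell\le N$, division by $1-x^2/\ell$ gives
\[
1+\frac{\epsilon_1\epsilon_2x+(D+1/\ell)x^2+\ell\epsilon_1'\epsilon_2'x^3}{1-x^2/\ell}.
\]
It remains to note that $D+1/\ell=\ell^{-1}(1-\ell\iota_1)(1-\ell\iota_2)+\iota_1\iota_2$.
\end{proof}

\begin{lemma}\label{lem:weight}
Let $\Psi$ be the inverse Mellin transform, along $\Re w=5/4$, of
\[
\frac{(2w-1)\zeta(2w)\pi^{-w/2}\Gamma(w/2)}{(2w+1)(3-2w)}.
\]
Then $\Psi(y)>0$ for all $y>0$, and $\Psi(y)\gg1$ for $0<y\le1$.
\end{lemma}

\begin{proof}
The displayed function is the product of $4\pi^{-w/2}\Gamma(1+w/2)$, of $(3-2w)^{-1}$, and of
\[
\frac{(2w-1)\zeta(2w)}{2w(2w+1)}=\int_1^\infty\sum_{n\le x}\Big(\frac{2n}x-1\Big)\frac{dx}{x^{2w+1}}
=\int_1^\infty\lfloor x\rfloor\Big(\frac{\lfloor x\rfloor+1}x-1\Big)\frac{dx}{x^{2w+1}}.
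\]
All three are Mellin transforms of non-negative functions, and the first of these functions is strictly positive. Thus $\Psi$ is positive and continuous. Moving the contour past $w=0$ shows that $\Psi(y)\to1/3$ as $y\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LS}}
The function
\[
\frac{(2w-1)e^{(w-1/2)^2}}{(2w+1)(3-2w)}\,\zeta_N(1+2w)\zeta_N(3-2w)\Big(\frac{n_1n_2}\pi\Big)^{w/2}\Gamma\Big(\frac w2\Big)Z(w)
\]
is odd under $w\mapsto1-w$, so its integral over $\Re w=1/2$ vanishes. Its integral over $\Re w=5/4$ therefore comes from the residue at $w=1$. It is $0$ if $n_1\ne n_2$, and $O(N\log 2N)$ if $n_1=n_2$.

On $\Re w=5/4$ we insert Lemma \ref{lem:psd}, expand $\zeta_N(3-2w)=\sum_jj^{2w-3}$ over $N$-smooth $j$, and write
\[
e^{(w-1/2)^2}=\frac1{2\sqrt\pi}\int_{\mathbb R}e^{-y^2/4-y/2}e^{yw}\,dy.
\]
Put $x=y+\frac12\log(n_1n_2)$ and $\phi(t)=e^{-t^2/8-t/4}$. Then
\[
e^{-y^2/4-y/2}\,e^{-\frac1{16}\log^2(n_1/n_2)}=\phi(x-\log n_1)\phi(x-\log n_2).
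\]
We multiply our integral by $a_{n_1}\overline{a_{n_2}}e^{-\frac1{16}\log^2(n_1/n_2)}$ and sum over $n_1,n_2$, getting
\[
\sum_{m,j}\frac1{j^3}\int_{\mathbb R}\Psi\Big(\frac m{j^2e^x}\Big)\sum_{n_1,n_2}a_{n_1}\overline{a_{n_2}}\phi(x-\log n_1)\phi(x-\log n_2)K_m(n_1,n_2)\,dx
\ll N\log(2N)\sum_n|a_n|^2.
\]
By Lemmas \ref{lem:psd} and \ref{lem:weight}, the integrand is non-negative for each $m,j,x$. We keep only $j=1$, squarefree $m\le N$, and $x\in[\log N,\log N+1]$, where $\Psi\gg1$. Cauchy--Schwarz in $x$ then gives \eqref{block} with $a_n$ replaced on the left by $a_n\int_{\log N}^{\log N+1}\phi(x-\log n)\,dx$. This integral is $\asymp1$ and $a_n$ is arbitrary, so the proof is complete. \qed

\begin{corollary}\label{cor:LS}
Let $\chi$ run over the non-principal real primitive characters of conductor at most $Q$. If $|a_n|\le\tau(n)$ and $1/2\le\Re s\le2$, then
\begin{align}
\sum_\chi\Big|\sum_{n\le N}a_n\chi(n)\Big|^2&\ll(Q+N)N(\log2QN)^C,\label{LS2}\\
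\sum_\chi|L(s,\chi)|^4&\ll Q(\log2Q)^C(2+|s|)^C.\label{LS4}
\end{align}
\end{corollary}

\begin{proof}
Each $\chi$ is $\big(\frac{\cdot}q\big)$, with $q$ odd and squarefree, times one of four characters of conductor dividing $8$, which we absorb into $a_n$. Writing $n=mj^2$ with $m$ squarefree, we obtain \eqref{LS2} from Theorem \ref{thm:LS} and Minkowski's inequality in $j$.

For $\Re s=1/2$, the approximate functional equation \cite[Theorem 5.3]{IK} and partial summation give
\[
|L(s,\chi)|^2\ll(2+|s|)^C\int_1^\infty\Big|\sum_{n\le x}\tau(n)\chi(n)\Big|\Big(1+\frac xQ\Big)^{-2}\frac{dx}{x^{3/2}}.
\]
On this line \eqref{LS4} follows from \eqref{LS2} and Minkowski's inequality. It is trivial for $\Re s=2$, and follows in between from the Phragm\'en--Lindel\"of principle for the vector $(L(s,\chi)^2)_\chi$.
\end{proof}

\section{Character sums over primes}\label{sec:primes}

In this section we prove Theorem \ref{thm:primes}. The constants $C$ may depend on $K$, but not on $B$.

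Write $n=2^ij^2q$ with $j,q$ odd and $q$ squarefree. Then $\E\X(n)=\mathbf 1_{q=1}$, and $\chi_p(n)=\big(\frac pq\big)$ unless $p^2\mid n$. The terms with $p^2\mid n$ contribute $O(1/X)$. Put $\theta_q(x)=\sum_{p\le x}\big(\frac pq\big)\log p$. We sum over $i,j$ and apply partial summation in $p$. It then suffices to show that, for any $A'$ and for $B$ large enough,
\begin{equation}\label{needq}
\sum_{q>1}\frac{\tau(q)^K}{\sqrt q}\Big(1+\frac{q\cL^B}X\Big)^{-2}|\theta_q(x)|\ll X\cL^{-A'}
\end{equation}
uniformly in $x\le2X$. We split into ranges $Q<q\le2Q$, written $q\sim Q$. By \eqref{LS2},
\begin{equation}\label{meansq}
\sum_{q\sim Q}|\theta_q(x)|^2\ll(Q+X)X(\log QX)^C.
\end{equation}
With Cauchy--Schwarz, this shows that the ranges $Q>X\cL^{-B/2}$ contribute $O(X\cL^{C-B})$. The ranges $Q<\cL^{B/2}$ are covered by the Siegel--Walfisz theorem.

Now let $\cL^{B/2}\le Q\le X\cL^{-B/2}$. We detect $p\equiv1\bmod8$ by characters, include the prime powers at a cost $O(\sqrt X\cL)$, and apply Vaughan's identity \cite[Section 13.4]{IK} with both parameters equal to $V=\cL^{B/8}$. The characters that occur are non-principal modulo $8q$, so the linear sums are $O(V^2\sqrt Q\cL^3)$ by P\'olya--Vinogradov. In the bilinear sums we restrict the variables to dyadic ranges $M_1,M_2\gg V$ with $M_1M_2\ll X$, and separate them by Perron's formula. By Cauchy--Schwarz and \eqref{LS2}, their total over $q\sim Q$ is
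\[
\ll\cL^C\max_{M_1,M_2}\big(X(Q+M_1)(Q+M_2)\big)^{1/2}
\ll\cL^CX\sqrt Q\Big(\frac QX+\frac1V+\frac1Q\Big)^{1/2}.
\]
Altogether $\sum_{q\sim Q}|\theta_q(x)|\ll X\sqrt Q\,\cL^{C-B/16}$. By H\"older's inequality and \eqref{meansq},
\[
\sum_{q\sim Q}\tau(q)^K|\theta_q|\le\Big(\sum_{q\sim Q}\tau(q)^{4K}\Big)^{1/4}\Big(\sum_{q\sim Q}|\theta_q|^2\Big)^{1/4}\Big(\sum_{q\sim Q}|\theta_q|\Big)^{1/2}\ll X\sqrt Q\,\cL^{C-B/32}.
\]
This proves \eqref{needq}. \qed

\section{Sieved moments}\label{sec:sieved}

In this section we prove Theorem \ref{thm:sieved}, treating the two parts together until the last step. In part (1) we take $r=1$, $h=h_*$, $a=0$ and $R=X^{1/200}$. In part (2) we take $r=2$.

\subsection{Introduction of the sieve}
For $m\ge1$ let $B_j(m)=\sum\mu(e)$, the sum being over those $e\mid m$ that are products of at most $2j$ distinct primes from $P_j$. By Bonferroni's inequality $B_j(m)\ge0$, and $B_j(p)=1$ for $p>X$. Put $\Omega=F_{-a}\prod_jB_j\ge0$. Since $\mathbf 1_{\ell\mid m}=1-\chi_m(\ell^2)$, we can write
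\[
\Omega(m)=\sum_{\substack{d\le R^{16}\\ d\text{ odd}}}\omega_d\chi_m(d),\qquad\sum_d|\omega_d|\ll R^{17}.
\]
Fix a smooth $\Phi\ge\mathbf 1_{[1,2]}$ supported in $[1/2,3]$, with Mellin transform $\hat\Phi$. By positivity,
\begin{equation}\label{defS}
\Av\big[A_r(p;h)^2F_{-a}(p)\big]\ll\cL\,\mathcal S,\qquad
\mathcal S=\frac1X\sum_{m\ge1}\Phi\Big(\frac mX\Big)\Omega(m)A_r(m;h)^2.
\end{equation}
Let $H=\gamma^rh$ and $\sigma=r(z_1+z_2)/2$. Define $c(n)$, supported on odd $n$, by
\[
\sum_nc(n)n^{-s}=\zeta^*(s+z_1)^r\zeta^*(s+z_2)^r.
\]
Then
\begin{equation}\label{Sopen}
\mathcal S=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}H(z_1)H(z_2)\sum_{d,n}\frac{\omega_dc(n)}{\sqrt n}\,\frac1X\sum_{m\ge1}\leg m{dn}m^\sigma\Phi\Big(\frac mX\Big)\,dz_1\,dz_2.
\end{equation}

\subsection{Poisson summation}
For odd $q$ let
\[
\cG_\nu(q)=\Big(\frac{1-i}2+\leg{-1}q\frac{1+i}2\Big)\sum_{x\bmod q}\leg xq e^{2\pi i\nu x/q}.
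\]
By \cite[Lemma 2.3]{So} this is multiplicative in $q$. If $\ell^\alpha\,\|\,\nu$ (with $\alpha=\infty$ for $\nu=0$) and $\beta\ge1$, then
\begin{equation}\label{gauss}
\cG_\nu(\ell^\beta)=\begin{cases}
\varphi(\ell^\beta),&\beta\le\alpha,\ \beta\text{ even};\\
-\ell^\alpha,&\beta=\alpha+1\text{ even};\\
\big(\frac{\nu\ell^{-\alpha}}\ell\big)\ell^{\alpha+1/2},&\beta=\alpha+1\text{ odd};\\
0,&\text{otherwise}.
\end{cases}
\end{equation}
Mellin inversion and the functional equation of the Hurwitz zeta function give Poisson summation in the form
\begin{multline}\label{poisson}
\frac1X\sum_{m\ge1}\leg mqm^\sigma\Phi\Big(\frac mX\Big)=X^\sigma\hat\Phi(1+\sigma)\frac{\cG_0(q)}q\\
+\frac1{2\pi i}\int_{(-\eta)}X^{\sigma+w-1}\hat\Phi(\sigma+w)\sum_{\nu\ne0}\frac{\Gamma_{\operatorname{sgn}\nu}(w)\cG_\nu(q)}{|\nu|^{1-w}q^w}\,dw,
\end{multline}
where $\Gamma_\pm(w)=(2\pi)^{w-1}\Gamma(1-w)(\sin\frac{\pi w}2\pm\cos\frac{\pi w}2)$. We insert this into \eqref{Sopen}. All functions below grow at most polynomially in vertical strips, so the rapid decay of $H$ and $\hat\Phi$ justifies our contour shifts.

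\subsection{The non-square frequencies}
Write $\nu=\nu_1\nu_2^2$ with $\nu_1\ne1$ squarefree, of either sign. The sum over $n$ equals $d^{1/2-w}D_{\nu,d}$, where
\[
D_{\nu,d}=\sum_n\frac{c(n)}{n^w}\frac{\cG_\nu(dn)}{\sqrt{dn}}.
\]
Put $s_i=z_i+w$, and suppose that $\Re s_i\ge1/2+\eta$. We compare this Euler product with $L^*(s_1,\chi_{\nu_1})^rL^*(s_2,\chi_{\nu_1})^r$, using \eqref{gauss}. For $\ell\nmid\nu_2d$ the ratio of the two Euler factors is $1+O(\ell^{-1-2\eta})$. If $\ell\mid\nu_2d$, with $\ell^\alpha\,\|\,\nu$ and $\ell^\lambda\,\|\,d$, the ratio is $O(\ell^{\lambda/2}(\alpha+2)^4)$. Hence $D_{\nu,d}$ continues holomorphically to this region, and
\[
D_{\nu,d}\ll\cL^Cd\,\nu_2^{1/2}\,|L^*(s_1,\chi_{\nu_1})L^*(s_2,\chi_{\nu_1})|^r.
\]
By \eqref{LS4}, the sum of $|\nu|^{-1-\eta}|D_{\nu,d}|$ over non-square $\nu$ is $O(d\,\cL^C(2+|s_1|+|s_2|)^C)$. We move both $z$-contours to $\Re z_i=1/2+2\eta$. The non-square frequencies thus contribute to $\mathcal S$ an amount
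\begin{equation}\label{nonsquare}
\ll R^{49}\cL^CX^{r/2-1}\sup_{\Re z=1/2+2\eta}|h(z)|^2.
\end{equation}
This is $O(X^{-1/4})$ in part (1). In part (2) it is $O(\cL^Ce^{-u/2})$, which is $O(1)$ if $B_0$ is large enough.

\subsection{The square frequencies}
Put $v=w-1$. Summing geometric series in \eqref{gauss}, we find that
\[
\sum_{j\ge1}\frac{\cG_{j^2}(q)}{j^{2-2w}q^w}=\zeta(-2v)e_v(q),\qquad\frac{\cG_0(q)}q=e_0(q),
\]
where $e_v$ is multiplicative and, for $\beta\ge1$,
\[
e_v(\ell^\beta)=\begin{cases}1-1/\ell,&\beta\text{ even};\\ \ell^{-1/2}(\ell^{-v}-\ell^v),&\beta\text{ odd}.\end{cases}
\]
The series
\[
\cE(v)=\cE(v;z_1,z_2)=\sum_{d,n}\frac{\omega_dc(n)}{\sqrt n}e_v(dn)
\]
converges absolutely for $\Re z_i>|\Re v|$. We move the $v$-contour from $\Re v=-1-\eta$ to $\Re v=-\eta$, crossing only the pole of $\zeta(-2v)$ at $v=-1/2$.

Since $e_{-1/2}(q)=\varphi(q)/q$, the function $\cE(-1/2)$ is $\zeta(1/2+z_1)^r\zeta(1/2+z_2)^r$ times a function that is holomorphic and $O(R^{17})$ in $\Re z_i>0$. The poles at $z_i=1/2$ are cancelled by the zeros of $H$. We can therefore move to $\Re z_i=2\eta$, and the residue contributes $O(X^{-1/2}R^{17}\cL^C)=O(X^{-1/4})$. We move to $\Re z_i=2\eta$ in the remaining terms as well. Up to this error and \eqref{nonsquare},
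\begin{equation}\label{Smain}
\mathcal S=\frac1{(2\pi i)^2}\int_{(2\eta)}\int_{(2\eta)}H(z_1)H(z_2)X^\sigma\Big(\hat\Phi(1+\sigma)\cE(0)+\frac1{2\pi i}\int_{(-\eta)}X^v\,W(v)\cE(v)\,dv\Big)dz_1\,dz_2,
\end{equation}
where $W(v)=\hat\Phi(1+\sigma+v)\Gamma_+(1+v)\zeta(-2v)$. On these contours $X^\sigma,X^v\ll1$. Moreover, for every $A\ge0$,
\begin{equation}\label{Wbound}
|vW(v)|+|v^2W'(v)|\ll_A(2+|\sigma|)^{A+C}(2+|v|)^{-A}.
\end{equation}

\subsection{Euler products}
Let $\Xi=(2+|z_1|)(2+|z_2|)(2+|v|)$ and
\begin{equation}\label{defK}
\mathcal K=\frac{(z_1-v)(z_2-v)}{(z_1+z_2)(z_1+v)(z_2+v)}=\frac1{z_1+z_2}-\frac{2v}{(z_1+v)(z_2+v)}.
\end{equation}

\begin{lemma}\label{lem:euler}
Let $\Re z_i=2\eta$, and suppose that $v=0$ or $\Re v=-\eta$. Then $\cE(v)\ll\Xi^C\mathcal B$, where
\[
\mathcal B=\frac{|\mathcal K|}{\cL|z_1z_2|}\quad\text{in part (1)},\qquad
\mathcal B=\cL^4u^{-1-4a+a^2/2}\prod_{i=1,2}\frac{(2+u|z_i|)^8}{|z_i|^3}\quad\text{in part (2)}.
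\]
If $|v|\ge2(|z_1|+|z_2|)$, then also $\cE'(v)\ll\Xi^C\mathcal B/|v|$.
\end{lemma}

\begin{proof}
The numbers $e_v(\ell^\beta)$, $\beta\ge0$, are the moments of the complex measure $\mu_\ell$ that gives mass $1/\ell$ to $0$ and mass $\frac12(1-1/\ell\pm e_v(\ell))$ to $\pm1$. For odd $\ell$ put
\[
f_\ell(\alpha,\alpha')=\int(1-\alpha+\alpha x^2)\,e^{-\alpha'ax/\sqrt\ell}\prod_{i=1,2}\big(1-x\ell^{-1/2-z_i}\big)^{-r}\,d\mu_\ell(x).
\]
We allow $|\alpha|,|\alpha'|\le2$ when $\ell\le R$, and take $\alpha=\alpha'=0$ when $\ell>R$. By the definition of $\Omega$,
\[
\cE(v)=\prod_j\cE_j\prod_{\ell>R}f_\ell(0,0),
\]
where $\cE_j$ is the sum of the Taylor coefficients of $\Pi_j=\prod_{\ell\in P_j}f_\ell$ of degree at most $2j$ in each of $\alpha,\alpha'$.

With $b_\ell=r(\ell^{-z_1}+\ell^{-z_2})-\alpha'a$, Taylor expansion gives $f_\ell=1+t_\ell/\ell+O(\ell^{-3/2})$, where
\[
t_\ell=-\alpha+\tfrac12b_\ell^2+\tfrac r2(\ell^{-2z_1}+\ell^{-2z_2})+b_\ell(\ell^{-v}-\ell^v)\ll1.
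\]
Differentiation in $v$ costs a factor $\log\ell$. Thus $f_\ell e^{-t_\ell/\ell}-1$ and its $v$-derivative are both $O(\ell^{-5/4})$.

By the prime number theorem, $\sum_{\ell\in I}\ell^{-1-s}\log\ell\ll|s|^{-1}+1+|s|$ for any interval $I$ on which $|x^{-s}|\le e$. We apply this with $s=z_i\pm v$, and with $s=\pm v$ when $I\subset[1,R]$. In the range $|v|\ge2(|z_1|+|z_2|)$, to which all our claims about derivatives refer, it shows that
\[
\frac{\partial}{\partial v}\sum_{\ell\in I}\frac{t_\ell}\ell\ll\Delta:=|v|^{-1}+1+|v|
\]
for every interval $I$ contained in $[1,R]$ or in $(R,\infty)$.

Hence $\Pi_j\ll1$ and $\partial_v\Pi_j\ll\Delta$ for $|\alpha|,|\alpha'|\le2$. By Cauchy's estimates, $\cE_j-\Pi_j(1,1)$ is $O(4^{-j})$, and its derivative is $O(4^{-j}\Delta)$. From now on take $\alpha=\alpha'=1$ in $t_\ell$ for $\ell\le R$. As $\sum4^{-j}$ and $\sum\ell^{-5/4}$ converge, we obtain
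\[
\cE(v)=\Theta(v)\exp\Big(\sum_\ell\frac{t_\ell}\ell\Big),\qquad\Theta\ll1,\quad\Theta'\ll\Delta.
\]
For both claims it now suffices to bound the exponential by $\Xi^C\mathcal B$. Its modulus is
\[
\asymp\frac{|Y|}{\log R}\,|\zeta(1+2z_1)\zeta(1+2z_2)|^{r(r+1)/2}|\zeta(1+z_1+z_2)|^{r^2}\prod_{i=1,2}\Big|\frac{\zeta(1+z_i+v)}{\zeta(1+z_i-v)}\Big|^r,
\]
where
\[
Y=\exp\Big(\sum_{\ell\le R}\frac{a^2/2-ar(\ell^{-z_1}+\ell^{-z_2})-a(\ell^{-v}-\ell^v)}\ell\Big).
\]
We have $|s\zeta(1+s)|^{\pm1}\ll(2+|s|)^2$ for $0<\Re s\le1$. In part (1), where $Y=1$, this gives the claim.

In part (2) the zeta factors are $\ll\Xi^C|z_1z_2|^{-3}|\mathcal K/(z_1+z_2)|^2$. Inserting $2v=(z_1+v)+(z_2+v)-(z_1+z_2)$ into \eqref{defK}, we see that $\mathcal K/(z_1+z_2)\ll\cL^2$. Finally, $\Re(\ell^{-v}-\ell^v)\ll\eta\log\ell$ for $\ell\le R$, and
\[
\sum_{\ell\le R}\frac{|1-\ell^{-z_i}|}\ell\le2\log(2+|z_i|\log R)+O(1).
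\]
Therefore $Y\ll u^{a^2/2-4a}\prod_i(2+u|z_i|)^8$, as required.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:sieved}}
For part (1), let $g(z)=\min(U^2,|z|^{-2})$. By \eqref{hstar} we have $h_*(z)/z\ll g(z)$, and $\int g^2\ll U^3$ on vertical lines. Let $k(s)=|s|^{-1}(1+|s|)^{-1}$, whose integral over a line $|\Re s|\asymp\eta$ is $O(\log\cL)$. By Lemma \ref{lem:euler}, \eqref{Wbound}, \eqref{defK} and the decay of $\gamma$, the right side of \eqref{Smain} is
\[
\ll\iint g(z_1)g(z_2)\Big(k(z_1+z_2)+\int\big(k(z_1+z_2)k(v)+k(z_1+v)k(z_2+v)\big)|dv|\Big)\frac{|dz_1\,dz_2|}{\cL}.
\]
By Young's convolution inequality this is $O(U^3(\log\cL)^2/\cL)$. Part (1) follows from \eqref{defS}.

In part (2), $\mathcal B$ does not depend on $v$. Let $t_0=2(|z_1|+|z_2|)\ge8\eta$. We ignore powers of $2+|z_i|$, which are absorbed by $\gamma$. By \eqref{Wbound}, the range $|v|\le t_0$ contributes to the inner integral in \eqref{Smain}
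\[
\ll\mathcal B\log(\cL t_0)\ll\mathcal B\,\frac\cL u(2+u|z_1|)(2+u|z_2|).
\]
In the range $|v|>t_0$ we integrate by parts against $X^v$. There $W\cE\ll\mathcal B/|v|$ and $(W\cE)'\ll\mathcal B/|v|^2$, so this range contributes $O(\mathcal B/(\cL t_0))=O(\mathcal B)$. Using \eqref{hcond}, we conclude that
\[
\mathcal S\ll1+\cL^5u^{-2-4a+a^2/2}\Big(\int_{(2\eta)}\frac{|h(z)|(2+u|z|)^9}{|z|^3}|dz|\Big)^2\ll\cL^5u^{4-4a+a^2/2}.
\]
Together with \eqref{defS}, this proves part (2). \qed

\section{Proof of Theorem \ref{thm:second}: the second moment}\label{sec:second}

We prove \eqref{goal1}. Let $B\ge1$ be admissible in Theorem \ref{thm:primes} with $A=K=1$, and take $U=B\log\cL$. Write $L=L(1/2,\chi_p)$ and $S=L-T_1$. Then
\[
L^2=S(2L-S)+T_1^2,
\]
and $\Av\,T_1^2\ll(\log\cL)^5$ by Theorem \ref{thm:sieved}(1).

Let $V(y)=\frac1{\pi i}\int_{(2)}\gamma(z)y^{-z}\,dz/z$ and $V_U(y)=\int\rho(t)V(ye^{Ut})\,dt$. Then $|V(y)|+|yV'(y)|\ll(1+y)^{-2}$. By \eqref{AFE},
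\[
L=\sum_{n\text{ odd}}\frac{\chi_p(n)}{\sqrt n}V\Big(\frac n{\sqrt p}\Big),\qquad
S=\sum_{n\text{ odd}}\frac{\chi_p(n)}{\sqrt n}V_U\Big(\frac n{\sqrt p}\Big).
\]
Thus $S(2L-S)=\sum_{n\text{ odd}}c_n(p)\chi_p(n)/\sqrt n$, with
\[
|c_n(x)|+X|c_n'(x)|\ll\tau(n)(1+ne^U/X)^{-2}.
\]
By Theorem \ref{thm:primes}, we may restrict to square $n$ at a cost $O(1)$ in the average. Now
\[
\sum_{\substack{n_1,n_2\text{ odd}\\ n_1n_2=\square}}\frac1{n_1^{1/2+z_1}n_2^{1/2+z_2}}=\frac{\zeta^*(1+2z_1)\zeta^*(1+2z_2)\zeta^*(1+z_1+z_2)}{\zeta^*(2+2z_1+2z_2)}.
\]
Since $S(2L-S)=L^2-T_1^2$, the squares contribute
\[
\frac1{(2\pi i)^2}\int_{(1/10)}\int_{(1/10)}M_{\log p}(z_1,z_2)\Big(\frac4{z_1z_2}-h_*(z_1)h_*(z_2)\Big)dz_1\,dz_2.
\]

In the term involving $h_*$ we move to $\Re z_i=2\eta$. In the notation of the previous section, this term is $\ll\iint g(z_1)g(z_2)k(z_1+z_2)|dz_1\,dz_2|\ll U^3\log\cL$.

In the other term we move $z_1$ to $\Re z_1=-1/5$. The new integral is $O(1)$. So is the contribution of the pole at $z_1=-z_2$, which does not depend on $p$. In the residue at $z_1=0$ we move $z_2$ to $\Re z_2=-1/5$, and obtain $P(\log p)+O(1)$ by \eqref{defP}. This proves \eqref{goal1}. \qed

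\section{Proof of Theorem \ref{thm:higher}: the higher moments}\label{sec:higher}

The case $k=2$ follows from Theorem \ref{thm:second}, so it remains to prove \eqref{goal2}. Fix $2<k\le4$.

\subsection{Moments of the mollifier}

\begin{lemma}\label{lem:moll}
For $b,\theta>0$ there is $0<c\le1/100$ such that $\Av F_b^\theta\ll(\log R)^{(b\theta)^2/2}$ for $3\le R\le X^c$.
\end{lemma}

\begin{proof}
Let $n\ge2$ be even, let $M\ge\theta$ be a fixed integer, and let $\delta>0$ be small in terms of $b$ and $\theta$. If $|x|\le\delta n$, comparison with the exponential series gives $E_n(bx)^\theta\le(1+2^{-n})E_n(b\theta x)$. If $|x|>\delta n$, then $E_n(bx)\le(|x|/\delta n)^ne^{b\delta n}$. Hence
\[
F_b^\theta\le\prod_j\Big((1+4^{-j})E_{2j}(b\theta\cQ_j)+(C\cQ_j/j)^{2Mj}\Big).
\]
The right side has the form $\sum_{n\le R^{6M}}c_n\chi_p(n)/\sqrt n$, with
\[
c_n\ll\prod_{\ell^\alpha\|n}\frac{C^\alpha}{\alpha!}\le\tau(n)^K
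\]
for some $K=K(b,\theta)$. If $c$ is small, Theorem \ref{thm:primes} allows us to replace $\chi_p$ by $\X$ and take expectations. The factors are then independent. Khintchine's inequality gives $\E(C\cQ_j/j)^{2Mj}\ll4^{-j}$, and
\[
\E E_{2j}(b\theta\cQ_j)\le\prod_{\ell\in P_j}\cosh\Big(\frac{b\theta}{\sqrt\ell}\Big)\le\exp\Big(\frac{(b\theta)^2}2\sum_{\ell\in P_j}\frac1\ell\Big).
\]
The lemma follows on taking the product over $j$.
\end{proof}

\subsection{Bounding the tail}

\begin{lemma}\label{lem:tail}
We have $\|T_2\|_2\ll\cL^3U^3$.
\end{lemma}

\begin{proof}
Write each odd integer as $nj^2$ with $n$ squarefree. We may replace $\chi_p(j^2)$ by $1$, since the terms with $p\mid j$ are $O(1)$ on the line $\Re z=2$. Summing over $j$, we get
\[
T_2(p)=\frac1{2\pi i}\int_{(2)}p^z\gamma(z)^2h_*(z)\frac{\zeta^*(1+2z)^3}{\zeta^*(2+4z)}\sum_{n\text{ odd}}\frac{\mu^2(n)\tau(n)\chi_p(n)}{n^{1/2+z}\prod_{\ell\mid n}(1+\ell^{-1-2z})}\,dz+O(1).
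\]
For the terms $n\le X$ we move to $\Re z=0$, which is possible because $h_*$ vanishes to order at least $3$ at the origin. By \eqref{hstar}, the factor in front of the sum has $L^1$-norm $O(U^3)$ on this line. By Theorem \ref{thm:LS}, the sum has mean square
\[
\ll\cL^2\sum_{n\le X}\frac{\tau(n)^2n}{\varphi(n)^2}\ll\cL^6.
\]
For the terms $2^iX<n\le2^{i+1}X$ we stay on $\Re z=2$, where Theorem \ref{thm:LS} bounds their norm by $O(2^{-i}\cL^3)$. Minkowski's inequality completes the proof.
\end{proof}

\subsection{The upper bound}
Take $U=B_0\log\cL$, and put $u_i=2^iU$ for $0\le i\le I$, where $\cL/2<u_I\le\cL$. Let
\[
h_i(z)=\frac{2(\kappa(u_iz)-\kappa(2u_iz))}z\quad(i<I),\qquad h_I(z)=\frac{2\kappa(u_Iz)}z.
\]
Then $2/z=h_*+\sum_ih_i$, so that by \eqref{AFE}
\[
L(\tfrac12,\chi_p)^2=T_2(p)+\sum_{i=0}^IA_2(p;h_i).
\]
By \eqref{kappa}, each $h_i$ satisfies \eqref{hcond} with $u=u_i$. For $i=I$ this uses that $u_I|z|\ge1$ on $\Re z=2\eta$.

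Fix $i$, and write $u=u_i$, $A=A_2(p;h_i)$ and $a=4-k$. If $k=4$, Theorem \ref{thm:sieved}(2) gives $\|A\|_2\ll\cL^3u^2$. If $k<4$, take $R=e^{cu}$ with $c$ from Lemma \ref{lem:moll} for $b=a$ and $\theta=k/a$. By \eqref{FF}, H\"older's inequality, Theorem \ref{thm:sieved}(2) and Lemma \ref{lem:moll},
\[
\Av|A|^{k/2}\le\big(\Av[A^2F_{-a}]\big)^{k/4}\big(\Av F_a^{k/a}\big)^{a/4}
\ll\big(\cL^6u^{k^2/2-4}\big)^{k/4}\big(u^{k^2/2}\big)^{a/4}=\big(\cL^3u^{k-2}\big)^{k/2}.
\]
In both cases $\|A\|_{k/2}\ll\cL^3u^{k-2}$. Since $k>2$, these bounds form a geometric series. With Lemma \ref{lem:tail} we obtain
\[
\|L(\tfrac12,\chi_p)\|_k^2\ll\cL^3U^3+\sum_{i\le I}\cL^3u_i^{k-2}\ll\cL^{k+1}.
\]

\subsection{The lower bound}
We follow the principle of \cite{HS}. Let $b=k-1$ and $R=X^c$, with $c$ from Lemma \ref{lem:moll} for $\theta=k/b$. We use the approximate functional equation with a positive weight,
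\[
L(\tfrac12,\chi_p)=\frac2{\Gamma(\frac14)}\sum_{n\ge1}\frac{\chi_p(n)}{\sqrt n}\int_{\pi n^2/p}^\infty e^{-t}t^{-3/4}\,dt.
\]
Theorem \ref{thm:primes} applies to $L(1/2,\chi_p)F_b(p)$, and all the resulting main terms are non-negative. We keep only $n=n_0e^2$, where $e\le X^{1/10}$ and $n_0$ is a product of at most $2j$ distinct primes from each $P_j$. This gives
\[
\Av[L(\tfrac12,\chi_p)F_b]+O(1)\gg\cL\prod_jY_j,
\]
where $Y_j\ge1$ is the sum of the Taylor coefficients, of degree at most $2j$ in each of $\alpha,\alpha'$, of
\[
\prod_{\ell\in P_j}\Big(\cosh\frac{\alpha'b}{\sqrt\ell}+\frac\alpha{\sqrt\ell}\sinh\frac{\alpha'b}{\sqrt\ell}\Big).
\]
This product is $O(1)$ for $|\alpha|,|\alpha'|\le2$. By Cauchy's estimates, $Y_j$ differs by $O(4^{-j})$ from its value at $(1,1)$. As $b^2/2+b=(k^2-1)/2$, we get $\Av[L(1/2,\chi_p)F_b]\gg\cL^{(k^2+1)/2}$. On the other hand, $\|F_b\|_{k/b}\ll\cL^{k(k-1)/2}$ by Lemma \ref{lem:moll}. H\"older's inequality now gives $\|L(1/2,\chi_p)\|_k\gg\cL^{(k+1)/2}$, which completes the proof of \eqref{goal2}. \qed

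\begin{thebibliography}{CFKRS}

\bibitem[AJS]{AJS} J. Andrade, H. Jung, A. Shamesaldeen, \emph{The integral moments and ratios of quadratic Dirichlet $L$-functions over monic irreducible polynomials in $\mathbb F_q[T]$}, arXiv:1807.06347.

\bibitem[AK]{AK} J. Andrade, J. Keating, \emph{Mean value theorems for $L$-functions over prime polynomials for the rational function field}, Acta Arith. \textbf{161} (2013).

\bibitem[BP]{BP} S. Baluyot, K. Pratt, \emph{Dirichlet $L$-functions of quadratic characters of prime conductor at the central point}, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1809.09992.

\bibitem[BBR]{BBR} V. Blomer, F. Brumley, M. Radziwi\l\l, \emph{Joint Linnik problems}, arXiv preprint (March 2026).

\bibitem[BF]{BF} H. Bui, A. Florea, \emph{Moments of Dirichlet $L$-functions with prime conductors over function fields}, arXiv:1909.00854.

\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005).

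\bibitem[FH]{FH} K. Ford, H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory \textbf{81} (2000).

\bibitem[GZ]{GZ} P. Gao, L. Zhao, \emph{Bounds for moments of quadratic Dirichlet $L$-functions of prime-related moduli}, Colloq. Math. \textbf{171} (2023).

\bibitem[Ha]{Ha} A. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem[HRS]{HRS} W. Heap, M. Radziwi\l\l, K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. \textbf{70} (2019).

\bibitem[HS]{HS} W. Heap, K. Soundararajan, \emph{Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika \textbf{68} (2022).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995).

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53 (2004).

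\bibitem[Ju]{Ju} M. Jutila, \emph{On the mean value of $L(1/2,\chi)$ for real characters}, Analysis \textbf{1} (1981).

\bibitem[KS]{KS} J. Keating, N. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{237} (2024).

\bibitem[P1]{P1} \emph{The second moment of quadratic Dirichlet $L$-functions of prime conductor}, preprint, arXiv:2612.25932.

\bibitem[P2]{P2} \emph{The quadratic large sieve on dyadic intervals}, preprint, arXiv:2612.48721.

\bibitem[RS]{RS} M. Radziwi\l\l, K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015).

\bibitem[SS]{SS} Q. Shen, J. Stucky, \emph{The fourth moment of quadratic Dirichlet $L$-functions II}, arXiv:2402.01497.

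\bibitem[So]{So} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=1/2$}, Ann. of Math. \textbf{152} (2000).

\bibitem[SY]{SY} K. Soundararajan, M. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem[Za]{Za} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, in: Modular functions of one variable VI, Lecture Notes in Math. 627 (1977).

\end{thebibliography}

\end{document}
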